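\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{\textbf{Asymptotically Optimal Labeling Schemes\\ for Graphs of Subexponential Expansion}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An adjacency labeling scheme names the vertices of a graph so that adjacency can be read from the two names alone. Bonamy, Gavoille and Pilipczuk gave labels of $(\frac43+o(1))\log n$ bits for planar graphs and other classes with product structure. Labels of $(1+o(1))\log n$ bits have since been found for those classes and for proper minor-closed classes.

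We prove that $(1+o(1))\log n$ bits suffice for every class of \emph{subexponential expansion}, with encoding in polynomial time and decoding in constant time. These classes also have induced-universal graphs with $n^{1+o(1)}$ vertices and edges. The hypothesis is sharp: the conclusion fails for exponential expansion with any base larger than~$1$.

We also locate a second threshold. Universal graphs with $n\log^{O(1)}n$ edges exist for the graphs of expansion at most $f$, where $f$ grows at least linearly, exactly when $f$ is bounded by a polynomial.
\end{abstract}

\section{Introduction}

A graph can be stored without a central data structure. Each vertex receives a bit string, its \emph{label}, and a fixed procedure decides from two labels whether their owners are adjacent. Such \emph{adjacency labeling schemes} go back to Kannan, Naor and Rudich~\cite{KNR}. The labels in an $n$-vertex graph are distinct, so about $\log n$ bits are necessary.\footnote{All logarithms are binary.} This paper asks how sparse a class of graphs must be for about $\log n$ bits to suffice.

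\paragraph*{Planar graphs and beyond.}
A class is \emph{flat} if its members are subgraphs of strong products $H\boxtimes P$, with $H$ of bounded treewidth and $P$ a path. Planar graphs are flat~\cite{DJMMUW}. Bonamy, Gavoille and Pilipczuk~\cite{BGP} showed that flat classes have labels of length $\frac43\log n+O(\log\log n)$. Their labels are decoded in constant time, and are computed in polynomial time whenever the embedding into $H\boxtimes P$ is. Dujmovi\'c et al.~\cite{DEGJMM} lowered the leading constant to~$1$. Later work reduced the second-order term and reached all proper minor-closed classes; see Table~\ref{tab:old}. These results for flat and minor-closed classes all rely on product structure.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\hline\hline
Graph class & Label length & Reference\\
\hline
trees & $\log n+O(1)$ & \cite{ADK}\\
bounded degree planar & $\log n+O(1)$ & \cite{RotDeg}\\
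bounded treewidth & $\log n+O(\log\log n)$ & \cite{GL}\\
 & $\log n+O(\log\log^* n)$ & \cite{RotTw}\\
flat & $\frac43\log n+O(\log\log n)$ & \cite{BGP}\\
 & $\log n+O(\sqrt{\log n\log\log n})$ & \cite{DEGJMM}\\
 & $\log n+O(\sqrt{\log n})$ & \cite{GJ}\\
 & $\log n+O(\log\log n)$ & \cite{RotB}\\
proper minor-closed & $\log n+O(\log^{3/4}n)$ & \cite{DGJMMW}\\
 & $\log n+O(\sqrt{\log n\log\log n})$ & \cite{RotB}\\
\hline
subexponential expansion & $(1+o(1))\log n$ & this paper\\
\hline\hline
\end{tabular}
\caption{Labeling schemes for sparse classes.}\label{tab:old}
\end{table}

\paragraph*{Our contribution.}
We replace product structure by a bound on density. A class has \emph{expansion at most $f$} if contracting disjoint subgraphs of radius at most $r$, in a subgraph of one of its members, never leaves more than $f(r)$ edges per vertex. Flat and proper minor-closed classes have polynomial expansion. So does every subgraph-closed class with strongly sublinear separators~\cite{DN16}. Subexponential expansion, meaning $f(r)=2^{o(r)}$, is much more permissive. For example, it allows every $m$-vertex graph in which each edge has been subdivided $\log m\log\log m$ times.

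We prove that every class of subexponential expansion has labels of length $(1+o(1))\log n$, with the same running times as in~\cite{BGP}. No embedding or decomposition has to be supplied. No exponential bound on the expansion gives the same conclusion.

The upper bound is quantitative, and Table~\ref{tab:new} shows what it yields. Our scheme is a \emph{pointer scheme}: the label of a vertex determines the identifiers of its out-neighbors in an orientation of bounded out-degree. For pointer schemes we also prove a lower bound on the second-order term. It shows that a term $O(\log\log n)$ cannot be guaranteed under any superpolynomial bound on the expansion.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\hline\hline
Expansion & Upper bound & Lower bound for some class\\
\hline
$r^{O(1)}$ & $O(\log\log n)$ & \\
$O(2^{r^\gamma})$, $0<\gamma<1$ & $O\big((\log n)^{(c+1)\gamma/(1+c\gamma)}\big)$ & $\Omega\big((\log n)^{\gamma/(1+\gamma)}\big)$, pointer schemes\\
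$2^{o(r)}$ & $o(\log n)$ & \\
$O(2^{\beta r})$, $0<\beta\le1$ & $O(\beta^{1/(c+1)}\log n)$ & $\Omega(\beta\log n)$, all schemes\\
\hline\hline
\end{tabular}
\caption{Our bounds on the label length minus $\log n$, for large $n$. The constant $c$ depends only on the degeneracy.}\label{tab:new}
\end{table}

The scheme gives every vertex a binary \emph{address} of at most about $\log n$ bits, so that adjacent vertices disagree in few positions. A vertex can then describe an out-neighbor by the difference of their addresses. To produce one position of the address, we delete a small share of the edges so that the rest has treedepth $n^{o(1)}$. We then give a common bit to each light subtree of the elimination forest. The Beck--Fiala theorem keeps the addresses evenly used, and reweighting the edges keeps most of them from being deleted often.

The main obstacle is to reach treedepth $n^{o(1)}$. The separator theorem of Plotkin, Rao and Smith~\cite{PRS} splits a graph in two. Applying it recursively takes $\log n$ rounds and involves minors of depth $\log^2n$, about which subexponential expansion need say nothing. We prove a version that shrinks the parts by a factor $n^{\Omega(1)}$ in one round. Then constantly many rounds, and minors of depth $O(\log n)$, are enough.

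Several ingredients come from earlier work. Paying for extra information with a shorter identifier is the key saving in~\cite{BGP}, which builds on~\cite{GL}. Describing a neighbor by a small change of address is central to~\cite{DEGJMM}. Deleting a small share of a graph to simplify it is the theme of Dvo\v r\'ak's fractional fragility~\cite{Dv16,Dv18}. Alon et al.~\cite{ADJMNS} used the Beck--Fiala method to construct universal graphs.

\paragraph*{Connections with universal graphs.}
A graph is \emph{induced-universal} for a family if it contains each member as an induced subgraph. It is \emph{edge-universal} if it contains each member as a subgraph. Labels of length $\lambda$ give an induced-universal graph with $O(2^\lambda)$ vertices~\cite{KNR}. Induced-universal graphs with $n^{1+o(1)}$ vertices and edges were constructed for planar graphs in~\cite{EJM} and for proper minor-closed classes in~\cite{DGJMMW}. We obtain them for all classes of subexponential expansion. Our lower bound for pointer schemes is derived from a lower bound on the number of edges of edge-universal graphs.

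\paragraph*{Organization.}
Section~\ref{sec:prelim} gives the definitions and states the theorems. Section~\ref{sec:td} reduces the treedepth, and Section~\ref{sec:addr} turns subgraphs of small treedepth into addresses. The scheme is assembled in Section~\ref{sec:general}. Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:conc} lists what we leave open.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. We write $[m]=\{1,\dots,m\}$, and $w(X)=\sum_{x\in X}w(x)$ for a weight function~$w$. A \emph{ball of radius $r$} is the set of vertices at distance at most $r$ from some vertex. A graph is \emph{$k$-degenerate} if each nonempty subgraph has a vertex of degree at most $k$. Such a graph has an orientation with out-degrees at most $k$, which can be found greedily.

\paragraph*{Labeling schemes.}
A \emph{labeling scheme} for a class consists of an Encoder and a Decoder. The Encoder assigns distinct bit strings to the vertices of any graph in the class. The Decoder decides adjacency from two such strings. The \emph{length} is the maximum size of a label over the $n$-vertex graphs of the class. Running times refer to a RAM with words of $O(\log n)$ bits and unit-cost arithmetic, shifts and bitwise operations.

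The next definition is property (P1) of~\cite{BGP}, without its requirements on running time.

\begin{definition}
A labeling scheme is a \emph{pointer scheme} if, for some constant $k$, each label $a$ determines an identifier $\iota(a)$ and a set $\Gamma(a)$ of at most $k$ identifiers with the following properties. The vertices of a graph have distinct identifiers, and vertices with labels $a,a'$ are adjacent exactly when $\iota(a)\in\Gamma(a')$ or $\iota(a')\in\Gamma(a)$.
\end{definition}

A pointer scheme of length $\lambda$ gives an edge-universal graph with $O(2^\lambda)$ edges: for each label $a$, join $\iota(a)$ to the members of $\Gamma(a)$.

\paragraph*{Elimination forests.}
In a rooted forest, a vertex counts as its own ancestor and descendant. The \emph{depth} of the forest is the largest number of ancestors of a vertex. An \emph{elimination forest} of $G$ is a rooted forest on $V(G)$ such that each edge of $G$ joins a vertex to one of its ancestors. The \emph{treedepth} of $G$ is the least depth of such a forest.

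\paragraph*{Discrepancy.}
We use the Beck--Fiala theorem in the following form.

\begin{lemma}[\cite{BF}; see also {\cite[Lemma~4.1]{ADJMNS}}]\label{lem:bf}
Given rational vectors $v_1,\dots,v_p$ of $\ell_1$-norm at most $W$, one can find in polynomial time a set $I\subseteq[p]$ with $\|\sum_{i\in I}v_i-\frac12\sum_{i\in[p]}v_i\|_\infty\le W$.
\end{lemma}

\paragraph*{Expansion.}
A \emph{depth-$r$ minor} of $G$ is obtained from a subgraph of $G$ by contracting disjoint connected subgraphs of radius at most $r$, called \emph{branch sets}. Let $\nabla_r(G)$ be the maximum of $|E(H)|/|V(H)|$ over the depth-$r$ minors $H$ of $G$. Let $\omega_r(G)$ be the order of the largest complete depth-$r$ minor. Then $\omega_r(G)\le2\nabla_r(G)+1$, and $G$ is $\floor{2\nabla_0(G)}$-degenerate.

\begin{definition}[\cite{NO}]
Let $\Ec(f)$ be the class of graphs $G$ with $\nabla_r(G)\le f(r)$ for all integers $r\ge0$. A class has \emph{subexponential expansion} if it is contained in $\Ec(f)$ for some $f(r)=2^{o(r)}$.
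\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
Every class of subexponential expansion has a pointer scheme of length $(1+o(1))\log n$, with a polynomial-time Encoder and a constant-time Decoder. Moreover, its $n$-vertex members have an induced-universal graph with $n^{1+o(1)}$ vertices and edges.
\end{theorem}

The scheme satisfies an explicit bound on every graph of bounded degeneracy.

\begin{theorem}\label{thm:quant}
For every $k\ge1$ there are a constant $c$ and a pointer scheme for $k$-degenerate graphs, with a polynomial-time Encoder and a constant-time Decoder, such that the following holds. If $G$ has $n$ vertices and $2\le d\le\log n$, then the labels of $G$ have length at most
\[
\log n+c\left(\frac{\log n}{d}+\log\omega_r(G)+\log\log n\right),\qquad\text{where } r=\floor{d^{c}\log n}.
\]
\end{theorem}

The first, second and fourth upper bounds of Table~\ref{tab:new} follow by taking $d=\log n$, $d=(\log n)^{(1-\gamma)/(1+c\gamma)}$ and $d=\max\{2,\beta^{-1/(c+1)}\}$, respectively. The lower bounds come from the next two theorems.

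\begin{theorem}\label{thm:exp}
Fix $0<\beta\le1$ and let $f(r)=3\cdot2^{\beta r}$. Every labeling scheme for $\Ec(f)$ has length at least $(1+\beta/8)\log n-O(1)$.
\end{theorem}

\begin{theorem}\label{thm:edges}
Let $f$ be nondecreasing, with $f(r)\ge8r+3$ for all $r$. Let $n\ge2$ and $\rho\ge1$ be integers with $f(\rho)\ge n^{1/\rho}$. Then every edge-universal graph for the $n$-vertex members of $\Ec(f)$ has $\Omega(n^{1+1/(140\rho)}/\rho)$ edges, where the implied constant is absolute.
\end{theorem}

If $f(r)\ge2^{r^\gamma}$, we can take $\rho=\ceil{(\log n)^{1/(1+\gamma)}}$. This gives the lower bound for pointer schemes in Table~\ref{tab:new}.

\section{Subgraphs of Small Treedepth}\label{sec:td}

The aim of this section is the following statement.

\begin{lemma}\label{lem:td}
Let $G$ have $n\ge2$ vertices and nonnegative integer edge weights $y$. Let $d\ge1$ be an integer, let $0<\eps\le1$ be rational, and put $\rho=\ceil{2(d+1)\log(n+1)/\eps}$. In polynomial time one can find a set $F\subseteq E(G)$ with $y(F)\le\eps\, y(E(G))$ and an elimination forest of $G-F$ whose depth $t$ satisfies
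\[
\log t=O\left(\frac{\log n}{d}+\log\omega_{3\rho}(G)+\log\rho\right).
\]
\end{lemma}

We first remove a few vertices so that every ball of radius $\rho$ is small. We then cut the rest into balls and recurse.

\subsection{Making all balls small}

For $K=2$, statements like the next one are closely related to~\cite{PRS} and to the bounds on shallow linkedness of Bousquet et al.~\cite{BCEJM}. We need a bound that is polynomial in all parameters, including $K$.

\begin{lemma}\label{lem:balls}
Let $H$ have $m\ge1$ vertices, let $K\ge2$ and $\rho\ge1$ be integers, and let $q=\omega_{3\rho}(H)+1$. In polynomial time one can find a set $S$ of at most $128(Kq)^9\rho^3$ vertices such that every ball of radius $\rho$ in $H-S$ has at most $m/K$ vertices.
\end{lemma}

\begin{proof}
Put $N=Kq$ and $\theta=1/(8N^4\rho)$. We construct rooted trees $T_1,T_2,\dots$ and sets $S_1,S_2,\dots$ as follows. If $H-(S_1\cup\dots\cup S_{i-1})$ has no ball of radius $\rho$ with more than $m/K$ vertices, we stop and return $S=S_1\cup\dots\cup S_{i-1}$. Otherwise, let $T_i$ be a breadth-first search tree of such a ball. Let $\sigma_i(x)$ be the number of descendants of $x$ in $T_i$ divided by $m$, with $\sigma_i(x)=0$ outside $T_i$. Define
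\[
S_i=\{x:\sigma_i(x)\ge\theta^2\}\qquad\text{and}\qquad C_i=\{x:\sigma_i(x)\ge\theta\}.
\]
We call $C_i\subseteq S_i$ the \emph{core} of $T_i$. It contains the root, since $\theta\le1/K$, and is closed under taking ancestors. Every vertex has at most $\rho+1\le2\rho$ ancestors, so $\sum_x\sigma_i(x)\le2\rho$. Hence $|S_i|\le2\rho/\theta^2$ and $|C_i|\le2\rho/\theta$.

If fewer than $N$ trees are built, then $|S|\le2N\rho/\theta^2=128N^9\rho^3$, as required. Suppose instead that $T_1,\dots,T_N$ exist. We shall find a complete depth-$3\rho$ minor of order $q$, which is a contradiction. The first step is an instance of dependent random choice~\cite{FS}.

\begin{claim}\label{cl:overlap}
There is a set $I\subseteq[N]$ of size $q$ such that $T_i$ and $T_j$ share at least $m/N^2$ vertices for all distinct $i,j\in I$.
\end{claim}
\begin{proof}
Call a pair of trees \emph{bad} if they share fewer than $m/N^2$ vertices. Choose a vertex of $H$ uniformly at random. The expected number of trees containing it exceeds $N/K=q$. The expected number of bad pairs among these trees is less than $1/2$. So for some vertex, the first number minus the second is at least $q$. Take the trees containing that vertex and discard one tree from each bad pair.
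\end{proof}

Let $C=\bigcup_{i\in I}C_i$. For distinct $i,j\in I$ we have
\begin{equation}\label{eq:cores}
\sigma_i(x)<\theta^2\qquad\text{for all }x\in C_j.
\end{equation}
Indeed, if $j<i$, then $T_i$ avoids $S_j\supseteq C_j$. If $j>i$, then $T_j$ avoids $S_i$. In particular, the cores are disjoint.

We now join every two of these $q$ cores by a path of length at most $2\rho$, so that the interiors of the paths are pairwise disjoint and avoid $C$. Suppose that $C_i$ and $C_j$ are next, and let $Z$ be the union of the interiors chosen so far. Then $|Z|\le q^2\rho$. Since $Z$ avoids $C$, we have $\sigma_i(z)<\theta$ for $z\in Z$.

Call a vertex of $T_i$ \emph{blocked} if it has an ancestor in $(C\setminus C_i)\cup Z$. By~\eqref{eq:cores}, the number of blocked vertices of $T_i$ is at most
\[
\left(\frac{2q\rho}{\theta}\cdot\theta^2+q^2\rho\cdot\theta\right)m\le3N^2\rho\theta m=\frac{3m}{8N^2}.
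\]
The same holds for $T_j$. By Claim~\ref{cl:overlap}, some common vertex of the two trees is blocked in neither. Its two paths to the roots form a walk of length at most $2\rho$ from $C_i$ to $C_j$ that avoids $Z$ and all the other cores in $C$. This walk contains the required path.

For $i<j$, add the interior of the path between $C_i$ and $C_j$ to $C_i$. This gives $q$ disjoint, pairwise adjacent branch sets of radius at most $3\rho$, the desired contradiction.

The algorithm need not know $q$. With any value in its place, each step removes at least a root, so the construction stops after at most $m$ steps with all balls small. We try the values $2,\dots,m+1$ and keep the smallest set.
\end{proof}

\subsection{Cutting into balls}

The second ingredient is standard region growing; see~\cite{GVY}. We include the short proof.

\begin{lemma}\label{lem:grow}
Let $H$ have at most $n$ vertices and nonnegative integer edge weights of total $Y$, and let $0<\alpha\le1$ be rational. In polynomial time one can partition $V(H)$ into sets, each contained in a ball of radius at most $\log(n+1)/\alpha$, so that the edges between different sets weigh at most $2\alpha Y$ in total.
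\end{lemma}

\begin{proof}
If $Y=0$, use singletons. Otherwise pick a vertex, and let $B_i$ be the ball of radius $i$ around it in the remaining graph. Let the \emph{volume} of $B_i$ be $Y/n$ plus the weight of the edges inside $B_i$. Take the least $i$ for which the edges leaving $B_i$ weigh at most $\alpha$ times its volume. Remove $B_i$ and repeat.

Each unsuccessful radius multiplies the volume by at least $1+\alpha\ge2^\alpha$. Volumes lie between $Y/n$ and $(n+1)Y/n$, so $i\le\log(n+1)/\alpha$. The volumes of the removed balls sum to at most $2Y$, which bounds the weight of the edges between them by $2\alpha Y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:td}]
Let $K=\ceil{n^{1/d}}$ and $\alpha=\eps/(2(d+1))$. Starting with $Q=V(G)$, process a nonempty set $Q$ as follows. Apply Lemma~\ref{lem:balls} to $G[Q]$ to get a set $S$. Apply Lemma~\ref{lem:grow} to $G[Q]-S$, put the edges between different parts into $F$, and recurse on the parts. Arrange $S$ in a rooted path and hang the forests of the parts below its last vertex. If $S$ is empty, take the union of these forests. The result is an elimination forest of $G[Q]-F$.

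Every part has at most $|Q|/K$ vertices, so the recursion has at most $d+1$ levels. The sets on one level are disjoint. Hence $y(F)\le2\alpha(d+1)\,y(E(G))=\eps\,y(E(G))$. The depth of the forest is at most $128(d+1)K^9(\omega_{3\rho}(G)+1)^9\rho^3$, and $d+1\le\rho$.
\end{proof}

\section{From forests to addresses}\label{sec:addr}

\subsection{Assigning the addresses}

Each position of the address will come from its own elimination forest. In the next lemma, the function $g$ prescribes which vertices must receive short addresses.

\begin{lemma}\label{lem:addr}
Let $G$ be oriented with out-degrees at most $k$, where $k\ge1$. For each $h\in[\Lambda]$, let $F_h\subseteq E(G)$ be given with an elimination forest of $G-F_h$ of depth at most $t$. Let $g$ assign positive integers to $V=V(G)$, and suppose that $L=\ceil{\log(2g(V))}$ is at most $\Lambda$. In polynomial time one can give each vertex $v$ a \emph{level} $\ell(v)\in\{0,\dots,L\}$, an \emph{address} $x(v)$ consisting of bits $x_h(v)$ for $\ell(v)<h\le L$, and an \emph{index} $i(v)\in[9t\Lambda^2]$, such that:
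\begin{enumerate}[label=(A\arabic*),noitemsep]
\item\label{a:id} the triples $(\ell(v),x(v),i(v))$ are distinct;
\item\label{a:short} $\ell(v)\ge\floor{\log g(v)}$ for every vertex $v$;
\item\label{a:arc} $\ell(v)\ge\ell(u)-\ceil{\log(4k)}$ for every arc $u\to v$;
\item\label{a:agree} $x_h(u)=x_h(v)$ whenever $uv\in E(G)\setminus F_h$ and both bits are defined.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_h(v)$ be the set of descendants of $v$ in the $h$-th forest. Define vertex weights $w$ by the linear system
\begin{equation}\label{eq:w}
w(v)=g(v)+\frac1{4k}\sum_{u\to v}w(u)+\frac1{4t\Lambda}\sum_{h=1}^{\Lambda}w(D_h(v)).
\end{equation}
This has the form $w=g+Aw$ for a nonnegative matrix $A$. A vertex has at most $k$ out-neighbors, and at most $t$ ancestors in each forest. So every column of $A$ has sum at most $1/2$. Hence $w=\sum_{j\ge0}A^jg$ is the unique solution, and it satisfies $w\ge g$ and $w(V)\le2g(V)\le2^L$. It can be computed by Gaussian elimination.

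Put $\ell(v)=\floor{\log w(v)}$. Then \ref{a:short} holds. So does \ref{a:arc}, because $w(v)\ge w(u)/(4k)$ for an arc $u\to v$.

Call $v$ \emph{$h$-active} if $\ell(v)<h$, that is, if $w(v)<2^h$. Group the $h$-active vertices by their topmost $h$-active ancestor in the $h$-th forest, and call the groups \emph{$h$-pieces}. An edge outside $F_h$ whose ends are both $h$-active lies within one $h$-piece. By~\eqref{eq:w}, the $h$-piece with topmost vertex $v$ has weight at most
\begin{equation}\label{eq:piece}
w(D_h(v))\le4t\Lambda\,w(v)<4t\Lambda\,2^h.
\end{equation}

We choose the bits $x_h$ for $h=L,L-1,\dots,1$, making $x_h$ constant on each $h$-piece. This ensures~\ref{a:agree}. Group the vertices of level at most $h$ by their bits $x_{h+1},\dots,x_L$, and call these groups \emph{$h$-cells}. We maintain the invariant
\begin{equation}\label{eq:cell}
w(X)\le\big(1+8t\Lambda(L-h)\big)\,2^h\qquad\text{for every $h$-cell $X$}.
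\end{equation}
It holds for $h=L$, where the only cell is $V$.

Assume it holds for some $h\ge1$. To each $h$-piece $P$ associate the vector $(w(P\cap X))_X$, indexed by the $h$-cells. Its $\ell_1$-norm is $w(P)$. Apply Lemma~\ref{lem:bf} to these vectors, and set $x_h=1$ on the selected pieces and $x_h=0$ on the others. An $(h-1)$-cell consists of the $h$-active vertices of some $h$-cell $X$ with a given value of $x_h$. By~\eqref{eq:piece}, its weight is at most $w(X)/2+4t\Lambda\,2^h$. This proves~\eqref{eq:cell} for $h-1$.

Finally, the vertices with level $h$ and a given address lie in one $h$-cell, and each weighs at least $2^h$. By~\eqref{eq:cell} there are at most $1+8t\Lambda^2\le9t\Lambda^2$ of them. Giving them distinct indices yields~\ref{a:id}.
\end{proof}

\subsection{Encoding a difference}

We could store the difference of two addresses as a list of positions, but reading the list would not take constant time. The Decoder only has to recognize the difference, so we use a fingerprint.

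\begin{lemma}\label{lem:code}
Let $d=2^b$ with $4\le d\le\Lambda$. Every integer $0\le z<2^\Lambda$ with at most $j$ ones in binary has a \emph{code} of $8bj+O(\Lambda/d+\log\Lambda)$ bits that, together with $b$ and $\Lambda$, determines $z$. The code can be computed in time $2^{O(\Lambda)}$. Given the code and an integer $0\le z'<2^\Lambda$, one can test whether $z'=z$ with $O(1)$ operations on words of $O(\Lambda)$ bits.
\end{lemma}

\begin{proof}
Write $z$ with $\ceil{\Lambda/b}$ digits in base $d$. At most $j$ digits are nonzero. Let $B=\ceil{2\Lambda/(db)}$, so that each residue class modulo $B$ contains at most $d/2$ digit positions. Let $n_i$ be the number of nonzero digits in positions congruent to $i$. The \emph{signature} of $z$ is $\sum_{i=0}^{B-1}n_id^i$. It has at most $bB\le2\Lambda/d+b$ bits.

An integer with this signature is specified by choosing, for each nonzero digit, its position within its residue class and its value. So at most $d^{2j}$ integers below $2^\Lambda$ share the signature of $z$. For each such $z'\ne z$, the difference $z-z'$ has fewer than $\Lambda$ prime factors. Let $p$ be the least prime dividing none of these differences. The $i$-th prime is at most $i^2$ for $i\ge2$, so $p\le(\Lambda\min\{d^{2j},2^\Lambda\})^2$. The code consists of the signature, $p$, and $z\bmod p$. It has the stated length, determines $z$, and can be found by exhaustive search.

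It remains to compute the signature of $z'$ in constant time. Let $e=(d^{\ceil{\Lambda/b}}-1)/(d-1)$ be the number all of whose digits are $1$, and let $e'=(d/2-1)e$. With $\wedge$ and $\vee$ denoting bitwise operations, the number
\[
\frac{2}{d}\cdot\Big(\big(((z'\wedge e')+e')\vee z'\big)\wedge\tfrac d2e\Big)
\]
has digit $1$ where $z'$ has a nonzero digit, and digit $0$ elsewhere. Its remainder modulo $d^B-1$ is the signature of $z'$, because every count is at most $d/2<d-1$.
\end{proof}

\section{General case}\label{sec:general}

We now combine the two preceding sections. Constants in this section may depend on $k$.

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Let $G$ be $k$-degenerate with $n\ge4$ vertices; smaller graphs can be padded with isolated vertices. Orient $G$ with out-degrees at most $k$. We describe a labeling for each power of two $d=2^b$ with $4\le d\le2\log n$, and the Encoder keeps the shortest. This suffices, as every value of $d$ in the statement can be rounded up to such a power by at most a factor of two. Put
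\[
\Lambda=4\ceil{\log n},\qquad \mu=d^{8k},\qquad \eps=\frac1{k\mu d}.
\]

\emph{Choosing the deleted edges.}
We choose $F_1,\dots,F_\Lambda$ in turn. Let $j_h(u)$ be the number of sets among $F_1,\dots,F_h$ that contain an arc leaving $u$, and let $\Phi_h=\sum_u\mu^{j_h(u)}$. Thus $\Phi_0=n$. To obtain $F_h$, apply Lemma~\ref{lem:td} with weight $y(u\to v)=\mu^{j_{h-1}(u)}$ on each arc. The total weight is at most $k\Phi_{h-1}$, so
\[
\Phi_h\le\Phi_{h-1}+\mu\,y(F_h)\le(1+1/d)\,\Phi_{h-1}.
\]
Write $j(u)=j_\Lambda(u)$ and $g(u)=\mu^{j(u)}$. Then $g(V(G))=\Phi_\Lambda\le n2^{2\Lambda/d}$. Hence $L=\ceil{\log(2g(V(G)))}$ satisfies
\begin{equation}\label{eq:L}
L\le\log n+2\Lambda/d+2\le\Lambda.
\end{equation}
Let $t\le n$ be the largest depth of the $\Lambda$ forests. Lemma~\ref{lem:td} gives
\begin{equation}\label{eq:t}
\log t=O\left(\frac{\log n}{d}+\log\omega_{3\rho}(G)+\log\rho\right),\qquad\text{where }\rho=O(\mu d^2\log n).
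\end{equation}

\emph{The labels.}
Apply Lemma~\ref{lem:addr}, and take $(\ell(u),x(u),i(u))$ as the identifier of $u$. For an arc $u\to v$, define
\[
z_{uv}=\sum_{\max\{\ell(u),\ell(v)\}<h\le L}\big(x_h(u)\oplus x_h(v)\big)\,2^{h-1}.
\]
By~\ref{a:agree}, this number has at most $j(u)$ ones in binary. The label of $u$ contains $b$, $\Lambda$, $L$ and the identifier of $u$. For each out-neighbor $v$, it also contains a \emph{pointer} consisting of:
\begin{itemize}[noitemsep]
\item the level $\ell(v)$ and the index $i(v)$;
\item the bits $x_h(v)$ with $\ell(v)<h\le\ell(u)$, of which there are $O(1)$ by~\ref{a:arc};
\item the code of $z_{uv}$ from Lemma~\ref{lem:code}.
\end{itemize}
There are $O(1)$ fields of $O(\log n)$ bits each. A header of $O(\log\log n)$ bits records their lengths.

\emph{Length.}
The address of $u$ has $L-\ell(u)$ bits. The rest of the label has at most
\begin{equation}\label{eq:rest}
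8kb\,j(u)+O\left(\frac{\log n}{d}+\log t+\log\log n\right)
\end{equation}
bits. By~\ref{a:short}, we have $\ell(u)\ge j(u)\log\mu\ge8kb\,j(u)$. So the bits missing from the address pay for the first term of~\eqref{eq:rest}. For a suitable $c=c(k)$ we have $3\rho\le(d/2)^c\log n$, and in particular $\log\rho=O(\log\log n)$. Now~\eqref{eq:L} and~\eqref{eq:t} give the claimed length.

\emph{Decoding.}
A pointer, together with the address of $u$, determines the identifier of its target. By~\ref{a:id}, we therefore have a pointer scheme. To test whether a pointer of $u$ refers to a vertex $v'$, the Decoder first compares the level, the index and the stored address bits with those of $v'$. It then computes the difference of the two addresses by shifts and an exclusive or, and runs the test of Lemma~\ref{lem:code}. Doing this for the at most $2k$ pointers of the two labels takes constant time.

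Since $2^\Lambda=n^{O(1)}$, every step of the Encoder takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The graphs of the class are $k$-degenerate for some fixed $k$. Moreover, $\log\omega_r(G)=o(\log n)$ uniformly over its $n$-vertex members whenever $r=O(\log n)$. Thus, for every fixed $d$, the scheme of Theorem~\ref{thm:quant} has length at most $(1+c/d+o(1))\log n$. The scheme does not depend on $d$, so its length is $(1+o(1))\log n$.

For the universal graph, fix a power of two $d\ge4$ and let $n$ be large. Repeat the construction above with the larger constant $\mu=d^{8kd}$, and again $\eps=1/(k\mu d)$. The estimates \eqref{eq:L}, \eqref{eq:t} and \eqref{eq:rest} remain valid. For fixed $d$ we still have $\rho=O(\log n)$, so $\log t=O(\log n/d)$ once $n$ is large. From $\mu^{j(u)}\le2^\Lambda$ we now get $8kb\,j(u)\le\Lambda/d$. Hence every label consists of an address and only $O(\log n/d)$ further bits.

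Let the vertices of $U$ be the labels used on the $n$-vertex members of the class. Join two labels when one points to the identifier of the other. Then $U$ is induced-universal and has $n^{1+O(1/d)}$ vertices. Each label points to at most $k$ identifiers, and each identifier belongs to at most $n^{O(1/d)}$ labels. So $U$ has $n^{1+O(1/d)}$ edges. As $d$ is arbitrary, the theorem follows.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{The leading term}

The sharpness of Theorem~\ref{thm:main} follows from the usual counting argument, applied to subdivided cubic graphs.

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $p=\ceil{1/\beta}\le2/\beta$, and let $m$ be the largest even integer not exceeding $n/(2p)$. Take a cubic graph on $m$ vertices, replace each edge by a path with $p$ edges, and add isolated vertices until there are $n$ vertices.

Consider a branch set of radius at most $r$ in this graph. Take a breadth-first search tree of it, and attach every edge leaving the branch set as a pendant edge. The root has at most three children. Every other vertex has at most two, and can have two only if it is a vertex of the cubic graph. A path from the root within the branch set meets at most $r/p+1$ such vertices. So at most $6\cdot2^{r/p}$ edges leave the branch set, and the graph belongs to $\Ec(f)$.

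There are at least $m^{m/2}2^{-O(m)}$ non-isomorphic cubic graphs on $m$ vertices~\cite{Bol}, and they give non-isomorphic subdivisions. The set of labels of a graph determines it up to isomorphism. If the labels have length at most $\lambda$, then
\[
\left(\frac{\mathrm{e}\,2^{\lambda+1}}{n}\right)^n\ge\binom{2^{\lambda+1}}{n}\ge m^{m/2}2^{-O(m)}.
\]
Therefore $\lambda\ge(1+\frac1{4p})\log n-O(1)\ge(1+\beta/8)\log n-O(1)$.
\end{proof}

\subsection{The second-order term}

Theorem~\ref{thm:edges} needs a different argument, because the class may have very few members. For expansion $O(2^{r^\gamma})$ with $\gamma<1/3$, there are only $n!\,2^{O(n)}$ labeled graphs on $n$ vertices~\cite{DN10}. We build a graph in which each of many disjoint paths represents an edge in $D$ nested random graphs at once. A universal graph loses a factor for each of the $D$ random graphs, and these factors multiply.

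\begin{proof}[Proof of Theorem~\ref{thm:edges}]
Let $U$ be an edge-universal graph with $m$ edges. It contains an $n$-vertex path, so $m\ge n-1$. Put
\[
D=4\rho,\qquad s=\floor{(n/(4D))^{1/(7D)}},\qquad M=s^7.
\]
We may assume that $s/D$ exceeds a large absolute constant, since otherwise the claimed bound is $O(n)$. Then $4DM^D\le n\le8DM^D$.

\emph{The construction.}
For each $i\in[D]$ and each word $\nu\in[M]^{i-1}$, take two new sets $A_\nu$ and $B_\nu$ of $s^5$ vertices each. Call their members \emph{$A$-hubs} and \emph{$B$-hubs} of \emph{rank} $i$. Independently for each $\nu$, choose a uniformly random set $H_\nu\subseteq A_\nu\times B_\nu$ of $M$ pairs, and number its pairs from $1$ to $M$. These pairs will not be edges.

A word $\tau\in[M]^D$ selects one pair $(a_i,b_i)$ of each rank $i$, namely pair number $\tau_i$ of $H_{\tau_1\dots\tau_{i-1}}$. For each such word add a new path $P_\tau=p_1p_2\dots p_{3D}$, together with the edges $p_ia_i$ and $p_{2D+i}b_i$ for $i\in[D]$. There are at most $4s^5M^{D-1}\le M^D$ hubs, and so at most $n$ vertices in all. Add isolated vertices to obtain an $n$-vertex graph $G$.

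\begin{claim}\label{cl:exp}
Every outcome $G$ belongs to $\Ec(f)$.
\end{claim}
\begin{proof}
We use the standard bound on $\nabla_r$ by strong coloring numbers (see~\cite{ER}), which we recall. Order the hubs by increasing rank, and put all other vertices after them. Say that $x$ \emph{reaches} $y$ if $y$ precedes $x$ and there is an $x$--$y$ path of length at most $4r+1$ whose interior vertices all follow $x$.

In a depth-$r$ minor, choose the branch set $X$ whose first vertex $x$ comes last. For each adjacent branch set $Y$, there is a path of length at most $4r+1$ in $X\cup Y$ from $x$ to the first vertex of $Y$. The first vertex on this path that precedes $x$ lies in $Y$ and is reached by $x$. Consequently, if no vertex reaches more than $\kappa$ vertices, then every depth-$r$ minor is $\kappa$-degenerate and $\nabla_r(G)\le\kappa$.

We have $3s^5\le n^{1/\rho}\le f(\rho)$. It therefore suffices to show that each vertex $x$ reaches at most $3s^5$ vertices for every $r$, and at most $8r+3$ vertices when $r<\rho$.

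If $x$ lies on $P_\tau$, then it reaches at most two vertices of $P_\tau$, at most $\min\{8r+1,2D\}$ hubs, and nothing else. This gives both bounds.

Now let $x\in A_\nu$ have rank $i$; the case of a $B$-hub is symmetric. The word $\nu$ selects pairs $(a_j,b_j)$ for $j<i$. Consider the set of all hubs and path vertices indexed by words with prefix $\nu$. Its only outside neighbors are these $a_j$ and $b_j$, which precede $x$. Its members that precede $x$ lie in $A_\nu\cup B_\nu$. So $x$ reaches at most $2s^5+2D\le3s^5$ vertices.

Suppose that $r<\rho$, so that $4r+1<D$. Give \emph{position} $j$ to each path vertex $p_j$ and to each $A$-hub of rank $j$. Give position $2D+j$ to each $B$-hub of rank $j$. The positions of adjacent vertices differ by at most one. Thus a path of length at most $4r+1$ from $x$ meets no $B$-hub. Let $W$ consist of $x$ and all hubs and path vertices indexed by words with a prefix $\nu e$, where pair number $e$ of $H_\nu$ contains $x$. No member of $W$ precedes $x$. The outside neighbors of $W$ are $B$-hubs and $a_1,\dots,a_{i-1}$. Hence $x$ reaches only vertices $a_j$ with $1\le i-j\le4r+1$, and there are at most $4r+1$ of them.
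\end{proof}

\emph{Traces in the universal graph.}
Let $\Delta=8m/M^D$, and call a vertex of $U$ \emph{light} if its degree is at most $\Delta$. At most $2m/\Delta=M^D/4$ vertices are not light. We shall prove that $\Delta^5\ge s$. This gives
\[
m\ge\frac{M^Ds^{1/5}}{8}\ge\frac{n\,s^{1/5}}{64D}=\Omega\big(n^{1+1/(140\rho)}/\rho\big),
\]
as required. So suppose that $\Delta^5<s$.

A \emph{trace} is a sequence $(\alpha_1,\beta_1),\dots,(\alpha_D,\beta_D)$ of pairs of vertices of $U$ for which there is a path $u_1\dots u_{3D}$ of light vertices with $u_i\alpha_i,\,u_{2D+i}\beta_i\in E(U)$ for all $i\in[D]$. With $R=s^8$, the number of traces is at most
\[
2m\,\Delta^{3D-1}\Delta^{2D}\le M^D\Delta^{5D}<R^D.
\]
Call a sequence of $i\le D$ pairs \emph{poor} if it is a prefix of fewer than $R^{D-i}$ traces. The empty sequence is poor, and no trace is poor. For a poor sequence $\pi$ of length less than $D$, let $X_\pi$ be the set of pairs that extend $\pi$ to a sequence that is not poor. Then $|X_\pi|<R$, and $X_\pi$ is empty unless $\pi$ is a prefix of a trace. These sets depend only on $U$.

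\begin{claim}\label{cl:random}
With positive probability, there are no $\nu$, $\pi$ and injection $A_\nu\cup B_\nu\to V(U)$ that maps $s^6$ pairs of $H_\nu$ into $X_\pi$.
\end{claim}
\begin{proof}
Fix $\nu$ and $\pi$. There are at most $\binom{R}{s^6}\le(\mathrm{e}s^2)^{s^6}$ choices for the $s^6$ image pairs. They must have at most $s^5$ distinct first entries and at most $s^5$ distinct second entries. So there are at most $(s^5)^{2s^5}$ ways to choose the preimages of these entries. Any $s^6$ given distinct pairs all belong to $H_\nu$ with probability at most $(M/s^{10})^{s^6}=s^{-3s^6}$. The probability of failure for $\nu$ and $\pi$ is therefore at most
\[
(\mathrm{e}/s)^{s^6}s^{10s^5}\le2^{-s^6},
\]
since $s$ is large. There are at most $M^D\cdot DR^D\le s^{16D}\le s^s$ choices of $\nu$ and $\pi$ with $X_\pi$ nonempty. A union bound finishes the proof.
\end{proof}

Fix an outcome $G$ as in Claim~\ref{cl:random}. By Claim~\ref{cl:exp}, it has a subgraph embedding $\varphi$ into $U$. Choose $\tau\in[M]^D$ uniformly at random, one letter at a time. Let $\pi_i$ be the image under $\varphi$ of the first $i$ pairs that $\tau$ selects. Whenever the first $i-1$ letters make $\pi_{i-1}$ poor, the next letter makes $\pi_i$ not poor with probability less than $s^6/M=1/s$. As $\pi_0$ is poor, $\pi_D$ is a trace with probability at most $D/s\le1/2$.

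On the other hand, the $M^D$ paths $P_\tau$ are disjoint. So at least three quarters of them are mapped entirely to light vertices, and for each of those $\pi_D$ is a trace. This contradiction proves that $\Delta^5\ge s$.
\end{proof}

We can now state the second threshold.

\begin{corollary}\label{cor:poly}
Let $f$ be nondecreasing, with $f(r)\ge8r+3$ for all $r$. The following are equivalent:
\begin{enumerate}[label=(\roman*),noitemsep]
\item $f$ is bounded by a polynomial;
\item $\Ec(f)$ has a pointer scheme of length $\log n+O(\log\log n)$;
\item the $n$-vertex members of $\Ec(f)$ have an edge-universal graph with $n\log^{O(1)}n$ edges.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:quant} with $d=\log n$ shows that (i) implies (ii). We saw in Section~\ref{sec:prelim} that (ii) implies (iii). Suppose that (i) fails, and let $C\ge140$ be an integer. There are arbitrarily large $\rho$ with $f(\rho)\ge\rho^C$. Put $n=\rho^{C\rho}$, so that $\log n\le\rho^2$ when $\rho$ is large. By Theorem~\ref{thm:edges}, an edge-universal graph needs $\Omega(n\rho^{C/140-1})$ edges, and hence $\Omega(n(\log n)^{C/280-1/2})$ edges. Since $C$ is arbitrary, (iii) fails.
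\end{proof}

\section{Conclusions}\label{sec:conc}

Subexponential expansion guarantees labels of $(1+o(1))\log n$ bits, and no exponential bound does. For pointer schemes, polynomial expansion is the threshold for a second-order term of $O(\log\log n)$.

Our bounds leave two gaps. First, the exponents in the second and fourth rows of Table~\ref{tab:new} do not match. In particular, we do not know whether expansion $O(2^{\beta r})$ allows labels of length $(1+O(\beta))\log n$. Second, Theorem~\ref{thm:edges} says nothing about schemes that are not pointer schemes. It therefore does not decide whether every class of polynomial expansion has labels of length $\log n+O(1)$.

\begin{thebibliography}{99}
\small
\bibitem{ADJMNS} N. Alon, N. Dodson, C. Jackson, R. McCarty, R. Nenadov, L. Southern. Universality for graphs with bounded density. arXiv:2311.05500.
\bibitem{ADK} S. Alstrup, S. Dahlgaard, M. B. T. Knudsen. Optimal induced universal graphs and adjacency labeling for trees. \emph{J. ACM} 64(4), 2017.
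\bibitem{BF} J. Beck, T. Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.} 3, 1981.
\bibitem{Bol} B. Bollob\'as. The asymptotic number of unlabelled regular graphs. \emph{J. London Math. Soc.} 26, 1982.
\bibitem{BGP} M. Bonamy, C. Gavoille, M. Pilipczuk. Shorter labeling schemes for planar graphs. SODA 2020; arXiv:1908.03341.
\bibitem{BCEJM} N. Bousquet, W. Cames van Batenburg, L. Esperet, G. Joret, P. Micek. Shallow brambles. arXiv:2502.04177.
\bibitem{DEGJMM} V. Dujmovi\'c, L. Esperet, C. Gavoille, G. Joret, P. Micek, P. Morin. Adjacency labelling for planar graphs (and beyond). \emph{J. ACM} 68(6), 2021.
\bibitem{DGJMMW} V. Dujmovi\'c, C. Gavoille, G. Joret, P. Micek, P. Morin, D. R. Wood. You can have it all: Small sparse induced-universal graphs for minor-closed classes. arXiv:2611.14194. Earlier version: arXiv:2605.06616.
\bibitem{DJMMUW} V. Dujmovi\'c, G. Joret, P. Micek, P. Morin, T. Ueckerdt, D. R. Wood. Planar graphs have bounded queue-number. \emph{J. ACM} 67(4), 2020.
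\bibitem{Dv16} Z. Dvo\v r\'ak. Sublinear separators, fragility and subexponential expansion. arXiv:1404.7219.
\bibitem{Dv18} Z. Dvo\v r\'ak. On classes of graphs with strongly sublinear separators. arXiv:1710.03117.
\bibitem{DN10} Z. Dvo\v r\'ak, S. Norine. Small graph classes and bounded expansion. \emph{J. Combin. Theory Ser. B} 100, 2010.
\bibitem{DN16} Z. Dvo\v r\'ak, S. Norin. Strongly sublinear separators and polynomial expansion. arXiv:1504.04821.
\bibitem{EJM} L. Esperet, G. Joret, P. Morin. Sparse universal graphs for planarity. \emph{J. London Math. Soc.} 108, 2023.
\bibitem{ER} L. Esperet, J.-F. Raymond. Polynomial expansion and sublinear separators. arXiv:1705.01438.
\bibitem{FS} J. Fox, B. Sudakov. Dependent random choice. \emph{Random Structures Algorithms} 38, 2011.
\bibitem{GVY} N. Garg, V. V. Vazirani, M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. \emph{SIAM J. Comput.} 25, 1996.
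\bibitem{GL} C. Gavoille, A. Labourel. Shorter implicit representation for planar graphs and bounded treewidth graphs. ESA 2007.
\bibitem{GJ} P. Gawrychowski, W. Janczewski. Simpler adjacency labeling for planar graphs with B-trees. SOSA 2022.
\bibitem{KNR} S. Kannan, M. Naor, S. Rudich. Implicit representation of graphs. \emph{SIAM J. Discrete Math.} 5, 1992.
\bibitem{NO} J. Ne\v set\v ril, P. Ossona de Mendez. Grad and classes with bounded expansion I, II. \emph{European J. Combin.} 29, 2008.
\bibitem{PRS} S. Plotkin, S. Rao, W. D. Smith. Shallow excluded minors and improved graph decompositions. SODA 1994.
\bibitem{RotTw} N. Rotbart. Adjacency labeling schemes of size $\log n+O(\log\log^*n)$ for graphs of bounded treewidth. arXiv:2611.03620.
\bibitem{RotB} N. Rotbart. Tight B-trees for adjacency labeling. arXiv:2611.11444.
\bibitem{RotDeg} N. Rotbart. Induced-universal graphs for bounded-degree planar graphs. arXiv:2612.19906.
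\end{thebibliography}

\end{document}
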